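\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\numberwithin{equation}{section}
\def\A{\mathbf A}\def\R{\mathbf R}\def\bc{\mathbf c}\def\bz{\mathbf z}\def\bk{\mathbf k}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cT{\mathcal T}
\def\fM{\mathfrak M}\def\fA{\mathfrak A}
\def\eps{\varepsilon}\def\ka{\kappa}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\res}{res}

\title{Rational points of bounded height on moduli spaces of vector bundles}
\author{Claude}
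\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution,
for the moduli space of stable vector bundles of arbitrary rank and fixed
determinant of coprime degree on a curve of genus at least two over a
number field. The proof lowers the rank by repeated Poisson summation,
applies a zero-free half-plane for Dedekind zeta functions in rank one,
and removes unstable reductions by a sieve along Hecke correspondences.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth Fano variety over a number field $F$, and let $H$ be
the height attached to an adelic metric on $-K_X$. For $U\subset X(F)$ put
$$N(U,B):=\#\{x\in U\mid H(x)\le B\}.$$
If $X(F)$ is Zariski dense, the conjecture of Manin \cite{FMT,BM}, in the
form given by Peyre \cite{Pe1,Pe2}, predicts that
$$N(U,B)\sim\alpha(X)\beta(X)\tau_H(X)\,B(\log B)^{\rk\Pic X-1}$$
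for the complement $U$ of a suitable thin set. Here $\tau_H$ is the
Tamagawa measure.

The general results towards this conjecture concern two kinds of
varieties. The circle method treats complete intersections in many
variables. Harmonic analysis treats varieties with a dense orbit of a
linear group: flag varieties \cite{FMT}, toric varieties \cite{BT},
compactifications of vector groups \cite{CLT}, and recently those of
solvable and semisimple groups \cite{Gr}. We use the Poisson formula for
varieties whose automorphism group is finite.

\begin{dfn}
Let $C$ be a smooth projective geometrically connected curve of genus
$g\ge2$ over $F$, let $r\ge2$, and let $\Lambda_0$ be a line bundle on $C$
of degree prime to $r$. Denote by $X$ the moduli space of stable bundles of
rank $r$ and determinant $\Lambda_0$. Denote by $X_{\rm exc}\subset X(F)$
the set of bundles $E$ which have a subbundle $0\ne E'\ne E$, defined over
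$F$, with $\chi(C,{E'}^*\otimes E/E')\le0$.
\end{dfn}

The variety $X$ is a fine moduli space. It is a smooth Fano variety of
dimension $(r^2-1)(g-1)$, with $\Pic X=\mathbf Z\Theta$ and $-K_X=2\Theta$
\cite{Ra,DN}. Thus $\alpha(X)=1/2$ and $\beta(X)=1$. Our main result is:

\begin{theo}\label{main}
The set $X_{\rm exc}$ is thin. For every continuous function $f$ on the
adelic space $X(\A)$,
$$\lim_{B\to\infty}\frac1B
\sum_{x\in X(F)\setminus X_{\rm exc},\ H(x)\le B}f(x)
=\frac12\int_{X(\A)}f\,d\tau_H .$$
\end{theo}

\begin{coro}
The conjecture of Manin and Peyre holds for $X$, for every rank $r$ and
every degree prime to $r$:
$$N(X(F)\setminus X_{\rm exc},B)=\tfrac12\,\tau_H(X(\A))\,B\,(1+o(1)).$$
\end{coro}

We obtain no error term. One ingredient is recent and so far available
only in preprints. It is used once, in Section 5.

\begin{theo}[\cite{CT,Liu}, extending \cite{OA}]\label{qrh}
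The Dedekind zeta function of every number field has no zeros with real
part greater than $31/32$.
\end{theo}

Any constant below $1$ which is independent of the field would suffice.

We regard a point of $X(F)$ as a bundle on an arithmetic surface. Its
logarithmic height is then the discriminant of this bundle. The related
geometric problems concern rational curves on $X$ \cite{MT} and moduli of
sheaves with large $c_2$ \cite{CW}. The sequence of Fourier transforms
which lowers the rank is the one behind the Whittaker expansion of
Piatetski-Shapiro and Shalika, in the geometric form due to Laumon
\cite{Lau}. The upper bounds follow the dimension counts of O'Grady
\cite{OG} and Langer's proof of the Bogomolov inequality \cite{La}. These
methods count all semistable sheaves on the surface, including those with
unstable fibres. To remove the latter we need a substitute for Ekedahl's
sieve \cite{Ek}. We obtain it from the Hecke correspondences of \cite{NR},
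by proving that the restrictions of our sheaves to closed points of $C$
equidistribute in spaces of lattices.

\medskip
Here is the plan of the paper.

Section 2 introduces adelic sheaves, their heights and their slopes.

Section 3 develops Fourier analysis on spaces of extensions.

Section 4 contains the upper bounds which control degenerate terms.

Section 5 treats rank one, and Section 6 proves a mass formula in every
rank.

Section 7 completes the proof of \ref{main}. The delicate point there is
the sieve at large primes, Proposition \ref{sieve}.

\section{Geometry of adelic sheaves}

Absolute values satisfy the product formula, and $q_v$ is the cardinality
of the residue field at $v$. Let $S$ be a finite set of places, containing
the infinite ones, outside of which $C$ has a smooth model. We enlarge it
when convenient. Let $K$ be the canonical bundle of $C$ and put
$E(n)=E\otimes K^n$.

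For an $F$-vector space $V$ with adelic norms, put $\|x\|=\prod_v\|x\|_v$.
Let $\theta(V)$ be the number of $x\in V$ with all $\|x\|_v\le1$, and put
$\theta^\circ=\theta-1$. If $\lambda_i$ are the successive minima and
$0\to V'\to V\to V''\to0$ is exact, the geometry of numbers gives
\begin{equation}\label{gon}
\begin{gathered}
\theta(V)\asymp\prod\max(1,\lambda_i^{-1})\asymp e^{\deg V}\theta(V^*),\\
e^{\deg V'}\theta(V'')\ll\theta(V)\ll\theta(V')\theta(V'').
\end{gathered}
\end{equation}

For a coherent sheaf $E$ on a curve, let $\mu^+(E)$ and $\mu^-(E)$ be the
extreme Harder--Narasimhan slopes of $E$ modulo torsion. Let $\cC_m$ be the
class of sheaves with $\mu^-\ge-m$. It is open, it is closed under quotients
and extensions, and it is bounded for given rank and degree.

Fix a rank $j$, a degree, and a large $n$. Let $Q$ be the smooth scheme of
\emph{framed sheaves}
$$0\to R_E\to\cO(-n)^N\to E\to0,\qquad E\in\cC_m,$$
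where the $N$ sections form a basis of $H^0(E(n))$. Put $G=GL_N$, and let
$\mathbf K\subset G(\A)$ be the standard maximal compact subgroup.

\begin{dfn}
An \emph{adelic sheaf} is a point $\cE=(q,\gamma)$ of
$$\fM=(Q(F)\times G(\A))/G(F)$$
whose generic fibre $E=E_q$ is a vector bundle. We give $\fM$ the quotient
of the product of the counting and Tamagawa measures. Let $\fM_\Lambda$ be
the part where $\det E\cong\Lambda$. A set of adelic sheaves is
\emph{bounded} if $\gamma q$ stays in a compact set
$\Omega=\Omega_S\times\prod_{v\notin S}Q(\cO_v)$.
\end{dfn}

For $v\notin S$, the coset $\mathbf K_v\gamma_v$ is the same as a
torsion-free model of $E$ over $\cO_v$ with special fibre in $\cC_m$.
Only bounded sets will occur. Each argument involves finitely many ranks,
degrees and values of $m$, none of which depends on $n$. We take $n$ large
enough for all of them.

The symbols $\ll$, $O(1)$ and $O_*(\cdot)$ may depend on $\Omega,m,n$ and on
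the parameter $d$ of Section 4. \emph{All other implied constants, and the
exponents $c,\delta,\eta$, are independent of these data.} They depend only
on $F,C,r$ and the divisor $D$ of Section 3. The number $\eps>0$ is
arbitrarily small.

An equivariant vector bundle on $Q$, with adelic norms which are smooth and
$\mathbf K$-invariant, assigns to $\cE$ an adelic vector space: its fibre at
$q$ with the norms $\|\gamma_v\cdot\|_v$. The same applies to products of
schemes $Q$. We write $\theta(\cA,\cB)$ for $\theta$ of the subspace
$\Hom(A,B)$ of $\Hom(H^0(A(n)),H^0(B(n)))$. Put
$$\chi(\cA,\cB)=\deg\det\RHom(A,B),\qquad\chi(\cE)=\chi(\cO,\cE),\qquad
\Delta(\cE)=-\chi(\cE,\cE).$$
Let $(2g-2)h(\cE)$ be the degree of the Deligne pairing
$\langle\det E,K\rangle$. Let $\bz\in\Pic^0(C)\otimes\R$ be the class of
$\det E-\frac{\deg E}{2g-2}K$. Put
$$\bc(\cE)=(\deg E,h(\cE),\bz),\qquad\bk=(2g-2,0,0),\qquad
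\bc^2=2h\deg E-|\bz|^2,$$
where $|\bz|^2$ is the N\'eron--Tate form. The \emph{type} of $\cE$
consists of its rank, its determinant, and the integer parts of $h$ and
$\chi$.

\begin{lem}\label{rr}
On bounded sets,
$$\chi(\cA,\cB)=\rk A\,\chi(\cB)+\rk B\,\bigl(\chi(\cA)+\bk\cdot\bc(\cA)\bigr)
-\bc(\cA)\cdot\bc(\cB)+O(1).$$
The error is a function of the determinants plus smooth functions of the
local points at $S$.
\end{lem}

\begin{proof}
Deligne's isomorphisms \cite{De} express $\det\RHom(A,B)$ through
determinants of cohomology and pairings of determinants. They extend from
bundles to framed sheaves by the resolutions above. On line bundles of
degree zero the pairing is the Poincar\'e bundle, whose height is the
N\'eron--Tate pairing.
\end{proof}

Let $A\subset E$ be a subbundle and $B=E/A$. The Iwasawa decomposition of
$\gamma$ with respect to $H^0(A(n))$ defines adelic sheaves $\cA$ and
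$\cB$. If $\deg A$ is bounded, then they are bounded, since Quot schemes are
proper. The functions $h$ and $\chi$ are additive up to errors as in
\ref{rr}. For $\ka\ge1$ put
$$\mu_\ka(\cE)=(h(\cE)+\ka\deg E)/\rk E.$$

\begin{lem}\label{slopes}
{\rm(i)} There is a Harder--Narasimhan filtration for $\mu_\ka$. We denote
its extreme slopes by $\mu^\pm_\ka$. Its factors, if of bounded degree,
satisfy $\mu^+_\ka-\mu^-_\ka=O(1)$.

{\rm(ii)} If $M$ is a fixed line bundle and $0\ne s\in\Hom(A,B\otimes M)$,
then
$$\mu^-_\ka(\cA)\le\mu^+_\ka(\cB)+\ka\deg M+\log\|s\|+O(1).$$

{\rm(iii)} Suppose that $\ka$, $h$, $\chi$ and $\mu_\ka^+$ are $O_*(L)$.
Then $H^0(E(n))$ has a basis of height $e^{O_*(L)}$. Every subbundle has
$h\le O_*(L)$, with a constant independent of $n$.
\end{lem}

\begin{proof}
Extend $K$ to an ample hermitian $\mathbf Q$-line bundle on a regular model
of $C$. The element $\gamma$ defines a hermitian lattice in $F^N$, and hence
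a hermitian torsion-free quotient sheaf with generic fibre $E$. Intersecting
its first Chern class with $K/(2g-2)$ gives $h$ up to $O(1)$, by continuity
of the Mahler measure. We use this version of $h$ to define $\mu_\ka$ for
subsheaves of all degrees. The filtration exists by \cite{Mo}, where it is
also shown that only finitely many saturated subsheaves have slope above a
given bound.

The norms given by the frame of $\cA$ dominate those induced from $\cE$, and
the two degrees differ by $O(1)$. So they differ by $O(1)$ on every
subsheaf. This proves (i). Assertion (ii) is the slope inequality for the
image of $s$.

For (iii), let $n_0$ be any integer such that the sheaves of our family are
$n_0$-regular. The first minimum of $H^0(E(n_0))$ is at least
$e^{-O_*(L)}$ by (ii), and its degree is $O_*(L)$ by \ref{rr}. This bounds
the last minimum. A basis generates every quotient of $E(n_0)$, so every
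quotient has $h\ge-O_*(L)$.
\end{proof}

For a filtration with factors of ranks $r_i$ and classes $\bc_i$, put
$\xi_{ik}=\bc_k/r_k-\bc_i/r_i$. Lemma \ref{rr} gives
\begin{equation}\label{disc}
\Delta(\cE)=\sum_i\frac{j}{r_i}\Delta(\cE_i)-\sum_{i<k}r_ir_k\,\xi_{ik}^2+O(1).
\end{equation}

\begin{lem}[Bogomolov inequality]\label{bog}
If $\mu^+_\ka(\cE)-\mu^-_\ka(\cE)\le\sigma$, then
$$\Delta(\cE)\ge c\ka\,(\mu^+(E)-\mu^-(E))^2-O(\sigma^2/\ka)-O(1).$$
If $E$ is semistable, then $\Delta(\cE)\ge-O(1)$ for every $\sigma$.
\end{lem}

\begin{proof}
If $E$ is semistable, there is a bundle $V$ with $\RHom(E,E\otimes V)=0$
\cite{Fa}. Finitely many $V$, defined over a finite extension, serve for all
$E$. Their theta functions are invariant sections of line bundles of degree
$\rk V\cdot\Delta+O(1)$. They are bounded on $\Omega$, so the product formula
gives the second assertion.

Otherwise take the least $\ka'\ge\ka$ for which some $A\subset E$ with
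$\mu(A)>\mu(E)$ has $\mu_{\ka'}(\cA)\ge\mu_{\ka'}(\cE)$. Such subbundles
have bounded degree. All $\ka'$-slopes of $\cA$ and $\cE/\cA$ are within
$O(\sigma)+O(1)$ of $\mu_{\ka'}(\cE)$. If $x=\mu(A)-\mu(E/A)$, it follows
that $-\xi_{12}^2\ge\ka'x^2-O(\sigma^2/\ka)-O(1)$. Apply \eqref{disc} and
induction on the rank.
\end{proof}

\section{Fourier analysis on spaces of extensions}

Fix a reduced effective divisor $D$ on $C$, possibly empty. A
\emph{$D$-structure} $\rho$ on $q\in Q(\A)$ is an $F$-form of the
$\A\otimes\cO_D$-module $E_q|_D$, which is required to be free. An adelic
sheaf determines a point $(\gamma q,\rho,h,\chi)$, with $\rho=E|_D$.

Let $\widetilde Q\to Q$ be the scheme of bases of $R_E|_D$. The matrix of
$R_E|_D\to\cO(-n)^N|_D$ defines a morphism $\res$ from $\widetilde Q$ to an
affine space. It is smooth, because $H^1(R_E^*\otimes E(-D))=0$. Along a
fibre of $\res$ the module $E|_D$ is constant, so $\rho$ can be kept fixed.

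\begin{dfn}\label{test}
Let $Y=(Y_v)$, with $Y_v\ge1$ and almost all $Y_v=1$. Put $|Y|=\prod Y_v$.
A \emph{test function of conductor $Y$} is a measurable
$\mathbf K$-invariant function $\Phi(q,\rho,h,\chi)\ll1$ with the following
properties. It is supported on $q\in\Omega$ and on a box of size $O(1)$ in
$(h,\chi)$. Along the fibres of $\res$, in fixed charts:

(i) its derivatives of order $k_v$ at the infinite places $v$, and of any
fixed order in $(h,\chi)$, are $\ll\prod Y_v^{k_v}$;

(ii) at a finite place it is constant on balls of radius $c_v/Y_v$. Here
$c_v=1$ for $v\notin S$, and the ball of radius $1$ is then the set of all
$\cO_v$-points of the fibre.
\end{dfn}

No regularity is required across the fibres, or in $\rho$.

For framed sheaves $A,B$ put $W_0=\Hom(\cO(-n)^{N_B},A)$ and
$W_1=\Hom(R_B,A)$. These are vector bundles on $Q_A\times Q_B$, and
$W_0\to W_1$ computes $\RHom(B,A)$. Pushout along $e\in W_1$ gives a framed
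extension $E_e$ of $B$ by $A$. This identifies $W_1$ with the scheme of
framed sheaves whose first $N_A$ sections frame a subsheaf. The unipotent
radical of the corresponding parabolic subgroup is $W_0$, and it acts by
translations.

For fixed $\cA$, we define \emph{test functions on extensions by $\cA$} as
in \ref{test}, using block triangular frames and keeping the block of $\cA$
fixed. All bounds are uniform in $\cA$. Put
$$\Sigma(\Phi;\cB)=e^{-\deg W_0}\int_{W_0(\A)/W_0(F)}
\sum_{e\in W_1(F)}\Phi(\cE_{e+u})\,du .$$

A $D$-structure on $E_e$ inducing given ones on $A$ and $B$ is a splitting
along $D$, taken modulo $U(F)$, where $U=\Hom(B|_D,A|_D)$. An extension with
such a splitting has a class in $\Ext^1(B,A(-D))$. This space is dual to
$\Hom(A(-D),B\otimes K)$. Fix a nontrivial character $\psi$ of $\A/F$. For an
adelic element $s$ of the dual space with $s|_D$ rational, put
$$\widehat\Phi(\cB,s)=\int_{W_1(\A)}\int_{U(\A)/U(F)}
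\Phi(e,\rho)\,\psi(-\langle s,(e,\rho)\rangle)\,d\rho\,de .$$
Here $de$ is normalized by the local norms.

\begin{prop}[Poisson formula]\label{poisson}
Let $A$ run over the subbundles of given rank and degree. For a constant
$c_0>0$,
\begin{equation}\label{unfold}
\int_\fM\sum_{A\subset E}\Phi(\cE,A)=c_0\int_{\cA}\int_{\cB}\Sigma(\Phi;\cB).
\end{equation}
For a test function on extensions by $\cA$,
\begin{equation}\label{pois}
\Sigma(\Phi;\cB)=e^{-\chi(\cB,\cA)}
\sum_{s\in\Hom(A(-D),B\otimes K)}\widehat\Phi(\cB,s).
\end{equation}
For $f\ge0$, integrating over bounded sets, we have
\begin{equation}\label{hall}
\int_\cE\sum_{A\subset E}f(\cA,\cB)\ll\int_\cA\int_\cB
f(\cA,\cB)\,e^{-\chi(\cB,\cA)}\,\theta(\cA,\cB\otimes K).
\end{equation}
\end{prop}

\begin{proof}
For \eqref{unfold}, unfold the sum to the parabolic subgroup and use the
Iwasawa decomposition of the Haar measure. Translating the argument of
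$\Phi$ in $\Sigma(\Phi;\cB)$ gives a function on the compact group
$\Ext^1(B,A(-D))\otimes\A/F$. This function is smooth: every translation can
be taken in $\Hom(R_B,A(-D))$, and is then along a fibre of $\res$. Its
Fourier series at $0$ is \eqref{pois}. For \eqref{hall}, take $D=\emptyset$
and a smooth majorant of the characteristic function of $\Omega$.
\end{proof}

Let $\cN$ be a line bundle on $C$ with an adelic metric, bounded up to
rescaling by ideles. We use it to normalize degrees and heights, and always
assume $\deg\cN\ge-m$. Let $A_0\supset\cN$ be a line bundle on $C$.

\begin{dfn}
A function $\Psi(\cE,s)$, where $s\in\Hom(A_0,E)$, is \emph{admissible of
conductor $Y$} if it has support in $\cE$ as in \ref{test} and satisfies the
following condition. For $\cA$ of rank one and $0\ne\iota:A_0\to A$, the
function $\Psi(\cE,\iota)$ on extensions by $\cA$ is $\omega(\iota)$ times a
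test function of conductor $YY'$. Here $\omega(\iota)$ is a rapidly
decreasing function of the norms of $\iota|_\cN$, it vanishes unless these
norms are at most $1$ at the finite places, and $Y'$ is the product of the
places $v\notin S$ on whose fibre $\cN\to\det\cA$ vanishes identically.
\end{dfn}

If all norms of $\iota|_\cN$ are at most $1$, then
$|Y'|\ll e^{h(\cA)-h(\cN)}$.

\begin{prop}\label{stable}
Let $\cA$ have rank one, with a nonzero map $\cN\to\cA$ of norms at most
$1$. Let $\Phi$ be a test function of conductor $Y$ on extensions by $\cA$.
Then $\widehat\Phi(\cdot,0)$ is a test function of conductor $Y$. The function
$\widehat\Phi$ is admissible of conductor $Y$, for $A_0=A(-D)\otimes K^{-1}$
and for a rescaling $\cN'$ of $\cN(-D)\otimes K^{-1}$ with
$h(\cN')=h(\cN)-O(\log|Y|)-O(1)$.
\end{prop}

\begin{proof}
Let $A'\subset B$, let $B'=B/A'$, and let $E'\subset E$ be the preimage of
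$A'$. Suppose that $s$ factors through $\iota:A_0\to A'$. Integrate first
over all $E$ with given $E'$ and $B$, and then over $E'$. The phase
$\langle s,(e,\rho)\rangle$ depends only on $E'$ and its $D$-structure, so it
is constant in the inner integral.

For fixed $E'$, the map $E\mapsto(B,\res E)$ to the fibre product over the
values of $\res B$ is smooth. Its fibres are affine spaces under
$\Hom(R_{B'},A(-D))$, since the corresponding $H^1$ vanishes. Integration
along them preserves \ref{test}(i) and (ii). So do the remaining
integrations, over $\res E$, $\rho$ and $E'$, which have bounded mass. The
case $A'=0$ gives the assertion about $s=0$.

Integration by parts along $\Hom(R_B,A(-D))$ gives the factor
$(1+\|s\|_v/Y_v^{2})^{-k}$ at an infinite place, for every $k$. Invariance in
the same directions gives $\|s\|_v\ll Y_v$ at a finite place.

Finally, we must impose $B\in\cC_m$ on the fibre at $v\notin S$. If the fibre
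of $\cA'$ is in $\cC_m$, this is equivalent to $B'\in\cC_m$. Otherwise it is
a condition modulo $v$, and $\cN'\to\det\cA'$ vanishes on the fibre because
$\deg\cN'\ge-m$. This accounts for $Y'$.
\end{proof}

We now define the main terms. Let $\widehat Q_\Lambda$ classify framed
sheaves $E$ together with an isomorphism $\det E\cong\Lambda$, a generator
of $\det H^0(E(n))$, and an isomorphism
$E|_D\cong\cO_D^{j-1}\oplus\Lambda|_D$ compatible with determinants. Let
$\Gamma$ be the group which changes these three data.

By the isomorphisms in \ref{rr}, the variety $\widehat Q_\Lambda$ has a
$G$-invariant gauge form. It is unique up to a scalar, because invariant
units are constant. Indeed, no power of the determinant of cohomology is
trivial on the stack of sheaves with fixed determinant. We use the same
convergence factors as for $G$. The product of the local volumes converges,
by the Siegel formula over finite fields \cite{HN}. Put
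$$\fA_\Lambda=\widehat Q_\Lambda(\A)/\Gamma(F).$$
The three data define $\rho$, $h$ and $\chi$ on $\fA_\Lambda$, so test
functions are functions on this space. A bounded set of given type has
Tamagawa measure $\ll e^\Delta$.

For a line bundle $A\supset A_0$ put
$$M(\Psi;A)=\int_{\fA_\Lambda}\sum_{\bar s}
\int_{s\in\Hom(A,E)(\A),\ s|_D=\bar s}\Psi(\cE,s)\,ds,$$
where $\bar s$ runs over the rational maps $A|_D\to E|_D$ which vanish
nowhere.

\begin{prop}\label{adelic}
Suppose that $\mu(E)-\deg A$ is large. Let $\Psi_\cA$ be the restriction of
$\Psi$ to extensions by $\cA$, where $\cA$ runs over the adelic frames of
$A$. Then
$$M(\Psi;A)=c_0\int_{\cA}\int_{\fA_{\Lambda\otimes A^{-1}}}
e^{-\chi(\cB,\cA)}\,\widehat{\Psi_\cA}(\cB,0).$$
\end{prop}

\begin{proof}
The group $\Gamma(F)$ is transitive on the $\bar s$. Unfolding gives an
integral over the variety $V$ of points of $\widehat Q_\Lambda$ with an
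injection $s$ having a fixed value on $D$. We also have $V=G\times^{P}V'$.
Here $P=GL_{N_B}\ltimes W_0$, and $V'$ is the vector bundle over
$\widehat Q_{\Lambda\otimes A^{-1}}$ of elements of $W_1$ with a splitting
along $D$. The Iwasawa decomposition turns the integral for this second
description into the right side, with the constant of \eqref{unfold}.

The two descriptions give two invariant gauge forms. The first is defined
where $H^1(A^{-1}\otimes E(-D))=0$. Elsewhere $E$ has a quotient line bundle
of degree at most $\deg A+\deg D+2g-2$, and this is a condition of
codimension at least two on $V'$. Thus the ratio of the two forms is an
invariant unit. It is constant, and the product formula applies.
\end{proof}

\section{Technical theorems}

Let $L$ and $d$ be large real numbers and put $\ka=L/2d^2$. Semistability
refers to $\mu_\ka$. In Sections 4--6, the symbol $o(1)$ denotes a quantity
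which tends to $0$ when first $L\to\infty$ and then $d\to\infty$. The rate
in $d$ does not depend on the bounded sets. All estimates are uniform for
$d$ in compact intervals.

We assume that $h(\cN)$ and $|\bz(\cN)|^2$ are $O_*(L)$. Put
$\mathbf H=(1,\ka,0)$. For $\cE$ of rank $j$ write
$$\bc(\cE)-j\,\bc(\cN)=\beta\,d\,\mathbf H+w,\qquad w\cdot\mathbf H=0,\qquad
|w|^2=-w^2/L,\qquad a=\chi(\cN,\cE)/L .$$
Thus $\beta/j=(\mu_\ka(\cE)-\mu_\ka(\cN))/2d\ka$. In this section slopes are
normalized in this way. By \ref{rr},
\begin{equation}\label{norm}
\Delta/L=\beta^2-|w|^2-2ja+o(1+|w|).
\end{equation}
We call $\cE$ \emph{moderate} if $\beta,|w|,a$ are bounded independently of
$d$. We call it \emph{almost semistable} if its normalized slopes differ by
$o(1)$. For such a sheaf, \ref{bog} gives
\begin{equation}\label{abound}
2ja\le\beta^2-|w|^2+o(1+|w|).
\end{equation}
Put $a^-=\max(0,-a)$.

\begin{lem}\label{strata}
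Let a moderate $\cE$ have a filtration with almost semistable factors
$\cE_i$, whose slopes are bounded and decrease up to $o(1)$. Then the
$\cE_i$ are bounded and moderate, and they have $e^{o(L)}$ possible types.
For fixed types and $f_i\ge0$,
$$\int_\cE\prod_if_i(\cE_i)\le
\exp\Bigl(\tfrac12\Delta-\tfrac12\sum\Delta_i+o(L)\Bigr)\prod_i\int f_i .$$
The first assertion also holds if the slopes do not decrease.
\end{lem}

\begin{proof}
The terms of the filtration have $h\le O_*(L)$ by \ref{slopes}(iii). Their
slopes are bounded, so their degrees are bounded. Summing \eqref{abound}
over the factors bounds $\sum|w_i|^2$, and then the $a_i$. The number of types
is a power of $L$, by the Mordell--Weil theorem.

By \ref{bog}, the space $\Hom(E_i,E_k\otimes K)$ has dimension $O(d)$. For
$i<k$ its first minimum is at least $e^{-o(d\ka)}$, by \ref{slopes}(ii). So
its $\theta$ is $e^{o(L)}$. Apply \eqref{hall} repeatedly, and note that
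$\chi(\cE_k,\cE_i)=\chi(\cE_i,\cE_k)+o(L)$.
\end{proof}

\begin{theo}\label{upper}
Integrate over almost semistable sheaves of rank $j$ and of a fixed type.

{\rm(i)} If $\Delta=O(L)$, then $\int1\le e^{\Delta+o(L)}$.

{\rm(ii)} If the type is moderate, then
$$\int\theta^\circ(\cN,\cE)\le
\exp\bigl(\tfrac12\Delta+L(\tfrac12\beta^2+(j-1)a^-+o(1))\bigr).$$
\end{theo}

\begin{proof}
First, (ii) implies (i) in the same rank. Choose $\cN$ with $|w|=o(1)$,
$\beta>0$ and $\beta^2=\Delta/L+\eps$. Then $a=\eps/2j+o(1)$. Poisson
summation for the complex $\RHom(\cN,E)$ gives
$\theta(\cN,\cE)\,\theta(\cE,\cN\otimes K)\gg e^{aL}$. The second factor is
$1$ by \ref{slopes}(ii). So $\theta^\circ(\cN,\cE)\ge1$, and (i) follows.

We prove (ii) by induction on $j$. For $j=1$, the line bundle
$\det\cE\otimes\cN^{-1}$ has degree $k$ and height $h$ with
$kh\le\beta^2L/2$. It has at most $\exp(\beta^2L/2+o(L))$ sections of norms
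at most $1$. For each nonzero one, the sheaves containing it have measure at
most $e^{\Delta/2+o(L)}$, by \ref{ideals}.

Let $j\ge2$. By induction and \eqref{norm}, a factor of rank $r_i<j$
satisfies
\begin{equation}\label{factor}
\int\theta(\cN,\cE_i)\le
\exp\bigl(\tfrac12\Delta_i+L(\tfrac12\beta_i^2+r_ia_i^-+o(1))\bigr).
\end{equation}
Given $0\ne s:\cN\to\cE$, let $\cE_0=\cA$ be the saturation of its image.
Let $\cE_1,\dots,\cE_l$ be the Harder--Narasimhan factors of $\cB=\cE/\cA$.
We use \eqref{hall} and the inequality
$$\theta(\cA,\cB\otimes K)\ll\prod_{i\ge1}\theta(\cN\otimes K^{-1},\cE_i).$$
By \ref{strata} and \eqref{factor}, the pairs $(\cE,s)$ with given types
have measure at most
\begin{equation}\label{pairs}
\exp\Bigl(\tfrac12\Delta+L\bigl(\tfrac12\beta^2-\Pi+
\sum_{i\ge1}r_ia_i^-+o(1)\bigr)\Bigr),\qquad
\Pi=\sum_{0\le i<k\le l}\beta_i\beta_k .
\end{equation}
It suffices to show that, up to $o(1)$,
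\begin{equation}\label{three}
\sum_{i\ge1}r_ia_i^-\le(j-1)a^-+\tfrac34\Pi .
\end{equation}

Put $\mu=\beta/j$ and $\mu_i=\beta_i/r_i$. Then $0\le\beta_0\le\mu$,
$\mu_1\ge\dots\ge\mu_l\ge\mu$ and $\sum_{i\ge1}r_i(\mu_i-\mu)\le\mu$. Hence
$\mu_i\le3\mu/2$ for $i\ge2$. By \eqref{abound},
$$a_0\le\tfrac12\mu\beta_0,\qquad a_i\le\tfrac34\mu\beta_i\ \ (i\ge2),\qquad
a_0+a_1\le\tfrac12\mu(\beta_0+\beta_1).$$
For the last inequality, apply \eqref{abound} to the Harder--Narasimhan
factors of the preimage of $\cE_1$ in $\cE$. Their slopes lie in $[0,\mu]$.

Let $I$ consist of $0$ and the $i\ge1$ with $a_i\ge0$. Then
$\sum_{i\ge1}a_i^-\le a^-+\frac34\mu\sum_{i\in I}\beta_i$. Multiply by the
largest $r_k$ with $k\notin I$, and use $r_k\mu\le\beta_k$. This gives
\eqref{three}.
\end{proof}

\begin{dfn}
A type is \emph{$\eta$-critical} if $|\beta-1|$, $|w|$ and $|a|$ are at most
$\eta$. A sheaf $\cA$ of rank one is \emph{$\eta$-small} if
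$\beta(\cA)\le\eta$ and there is a nonzero map $\cN\to\cA$ of norms at most
$1$. A function \emph{satisfies $(*)$} if, at some fixed finite place $p$,
the sheaves $E_p$ on $C_{F_p}$ in its support have
$$\mu^-(E_p)\ge\deg\cN+d/2r.\eqno(*)$$
\end{dfn}

An effective divisor of degree $k$ and height $h$ has
$|\bz|^2\le O(kh)+O(1)$. So an $\eta$-small sheaf has $|w|=O(\eta)+o(1)$.

\begin{prop}\label{saving}
Let $j\ge2$, and let $\eta_2,\eta_1,\eta$ be chosen sufficiently small, in
this order. Consider pairs $(\cE,s)$, where $\cE$ has a given $\eta$-critical
type and $s:\cN\to\cE$ is nonzero of norms at most $1$. Let $\cA$ and $\cB$
be as above. For large $d$, each of the following sets has measure
$\ll e^{(1-c)L}$:

{\rm(i)} $\cE$ is semistable, and either $\cA$ is not $\eta_1$-small or
$\cB$ is not semistable;

{\rm(ii)} $j\ge3$, the sheaves $\cE$ and $\cB$ are semistable, $\cA$ is
$\eta_1$-small, and $\Delta(\cA)\ge\eta_2L$;

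{\rm(iii)} $\cA$ is $\eta_1$-small, $\cB$ is semistable, and $\cE$ satisfies
$(*)$ but is not semistable.
\end{prop}

\begin{proof}
We omit errors $O(\eta)+o(1)$ and measure exponents in units of $L$.

(i) By \eqref{pairs} and \eqref{three}, the exponent is at most $1-\Pi/4$.
Here $\Pi\ge\min(\eta_1/2,j^{-2})$.

(ii) We have $a(\cB)\ge\tau:=\eta_2/4$. Rescale $\cN$ so that its height
increases by $\tau L/d$. The space $\Hom(\cN,B)$ has dimension
$d(1+O(\eta_1))$ if $\mu^-(B)\ge\deg\cN+2g$. In that case the rescaling
divides $\theta(\cN,\cB)$ by at most $e^{(\tau+O(\eta_1))L}$. It lowers
$\beta(\cB)$ by $(j-1)\tau$ and keeps $a(\cB)\ge-O(\eta_1)$. Using
\eqref{factor} after rescaling therefore lowers the exponent in
\eqref{pairs} by $(j-2)\tau-O(\tau^2+\eta_1)>0$.

Suppose instead that $\mu^-(B)<\deg\cN+2g$. By \ref{bog}, there is a
$\ka'\ge\ka$ with $\ka'=O(\ka)$ for which $\cB$ is strictly semistable.
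Such pairs do not satisfy $(*)$. We exclude them from (ii), which is thus
asserted, and will be used, \emph{only for pairs satisfying $(*)$}.

(iii) Let $\cE_1,\dots,\cE_l$ be the Harder--Narasimhan factors of $\cE$.
Their slopes lie in $[0,\nu]$, where $\nu=1/(j-1)$, and
$\sum r_i(\nu-\mu_i)=\nu$. The image of $s$ in $\cE_l$ is nonzero, since
otherwise $\cE_l$ would be a quotient of $\cB$. Put $r_i'=r_i$ for $i<l$ and
$r_l'=r_l-1$. By \ref{strata} and \ref{upper}, the exponent is at most
$$1-\sum_{i<k}\beta_i\beta_k+\sum_ir_i'a_i^- .$$
We have $a_i\le\mu_i\beta_i/2$, $\mu_i\ge\nu/2$ for $i<l$, and
$r_l'\nu\le\beta_l$. Choose $k$ with $a_k<0$ and $r_k'$ maximal, if there is
one. The last sum is at most $r_k'\sum_{a_i\ge0}a_i$. Now
$r_k'a_i\le\beta_k\beta_i$, with an extra factor $\frac12$ if $i$ or $k$
equals $l$. So the exponent is at most $1-\nu\beta_l/4$.

If $r_l\ge2$, then $\beta_l\ge\nu$. If $r_l=1$, the section gives
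$h(\cE_l)\ge h(\cN)-O(1)$, and $(*)$ gives $\beta_l\ge1/4r$.
\end{proof}

\begin{prop}\label{walls}
Consider sheaves of a given type with $j\ge2$ and $\Delta=L+O(1)$. For large
$d$, the following sets have measure $\ll e^{(1-1/4j)L}$:

{\rm(i)} the almost semistable sheaves which have a proper subbundle of the
same slope up to $o(1)$;

{\rm(ii)} the sheaves which are semistable for exactly one of two large
values of $d$;

{\rm(iii)} the semistable sheaves with $\mu^+(E)-\mu^-(E)\ge d/4r$.
\end{prop}

\begin{proof}
In (i) the two factors are almost semistable. By \eqref{disc},
$\Delta_1+\Delta_2\le(1-1/j)\Delta+o(L)$. Apply \ref{strata} and
\ref{upper}(i).

A sheaf in (ii) is strictly semistable for an intermediate value $\ka'$.
Round $\ka'$ up to an integer and sum (i) over $\ka'$.

By \ref{bog}, a sheaf in (iii) is not semistable for $C\ka$, where $C$ is a
large constant. So (ii) applies.
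\end{proof}

\section{Analytic properties of zeta functions in rank one}

We prove the following three statements together, for $j\le r$. In each of
them $d$ is sufficiently large, and $m$ is sufficiently large. Let
$\fM^{ss}_\Lambda$ be the semistable part of $\fM_\Lambda$.

\begin{theo}[Mass formula]\label{mass}
There is a $\delta>0$ such that, for every test function of conductor
$|Y|\le e^{\delta L}$ supported where $\Delta=L+O(1)$,
$$\int_{\fM^{ss}_\Lambda}\Phi=\int_{\fA_\Lambda}\Phi+O_*(e^{(1-\delta)L}).$$
This is uniform for $h$ and $|\bz|^2$ of size $O_*(L)$.
\end{theo}

\begin{prop}\label{ext}
Let $j\ge2$. There are $\eta,\delta>0$ with the following property. Let
$\cA$ be $\eta$-small, with $\Delta(\cA)\le\eta L$ if $j>2$. Let $\Phi$ be a
test function on extensions of rank $j$ by $\cA$. Suppose that it is
$\eta$-critical, satisfies $(*)$, and has $|Y|\le e^{\eta d\ka}$. Then
$$\int_{\fM^{ss}_\Lambda}\Sigma(\Phi;\cB)=
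\int_{\fA_\Lambda}e^{-\chi(\cB,\cA)}\widehat\Phi(\cB,0)
+O_*(e^{(1-\delta)L-\Delta(\cA)/2}).$$
\end{prop}

\begin{prop}\label{sec}
Let $j\ge2$. There are $\eta,\delta>0$ with the following property. Let
$\Psi$ be admissible and $\eta$-critical, satisfy $(*)$, and have
$|Y|\le e^{\eta d\ka}$. Then
$$\int_{\fM^{ss}_\Lambda}\sum_{s\ne0}\Psi(\cE,s)=
\sum_{D'}M(\Psi;A_0(D'))+O_*(e^{(1-\delta)L}).$$
Here $D'$ runs over a finite set of effective divisors with
$\deg A_0(D')\le\deg\cN+d/100r$. This set contains $0$ if $A_0=\cN$.
\end{prop}

In this section we prove \ref{mass} for $j=1$ and \ref{ext} for $j=2$.

Fix an adelic model of the determinant. The sheaves of rank one with this
determinant are described by the data $Z=(Z_v)$ of the Appendix, with
$N(Z)\asymp e^{\Delta/2}$. Fix a large integer $k$. Write $Z=Z_1+Z_2$, where
$Z_1$ consists of those $Z_v$ with $v\notin S$ and $Y_v=1$ which have
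colength at most $k$ and are disjoint from $D$. By \ref{ideals},
\begin{equation}\label{z2}
\int N(Z_2)^{-1-1/k}\,dZ_2\ll|Y|^\eps .
\end{equation}

Adding $Z_1$ does not change the $\cO_v$-module $\cE|_D$. Two surjections
from $\cO_v^N$ onto this module differ by an element of $\mathbf K_v$. So the
two sheaves have frames with the same image under $\res$. A test function
therefore depends on $Z_1$ only through the variable $\chi$, which is
translated by $-\log N(Z_1)$.

\begin{proof}[Proof of \ref{mass} for $j=1$]
For fixed $Z_2$, the series $\sum N(Z_1)^{-z}$ is $\zeta_F(z-1)$ times an
Euler product which converges absolutely for $\Re z>3/2$. Apply Mellin
inversion, move the contour to $\Re z=8/5$, and integrate over $Z_2$ using
\eqref{z2}. For $|Y|\le e^L$ the error is
\begin{equation}\label{one}
\ll e^{4\Delta/5+\eps L}.
\end{equation}
The measure given by the gauge form at $v$ is $N(Z_v)^{-2}$ times the Haar
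measure. So the residue at $z=2$ is the Tamagawa integral.
\end{proof}

\begin{lem}\label{typeI}
Let $j=2$ in \ref{ext}. Allow $\cB$ to have arbitrary $Z$, and freeze the
variable $\chi$ of $\Phi$ at any value. For small $\eta$,
$$\sum_{s\ne0}\widehat\Phi(\cB,s)\ll e^{(1/2-c_1)L},\qquad c_1=1/10r.$$
\end{lem}

\begin{proof}
The term $s=0$ is $O(1)$. By \eqref{pois}, the full sum vanishes unless there
is a bounded rational extension of $\cB$ by $\cA$ satisfying $(*)$. Push it
out along $\cA\to\det\cA$, and call the result $\cE$. Take $\cN'$ from
\ref{stable}, twisted once more by $K^{-1}$. By \eqref{gon}, the sum is
$$\ll\theta(\cN',\cB)\ll e^{O(\eta)L}\theta(\cN',\cE).$$

Put $h'=h(\cE)-2h(\cN')=d\ka(1+O(\eta))$. If two sections of $\cE$ are
generically independent, their wedge product shows that the product of their
heights is $\gg e^{-h'}$. Comparing with the given section of $\det\cA$, we
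see that all successive minima are $\gg e^{-h'}$. Moreover, the sections of
height much smaller than $e^{-h'/2}$ lie in one line subbundle. By $(*)$ they
span a space of dimension at most $(1-1/2r+O(\eta))d$. The whole space has
dimension $(1+O(\eta))d$. Hence
$\log\theta(\cN',\cE)\le(1-1/4r+O(\eta))\,d^2\ka$.
\end{proof}

Fix $s\ne0$ and $Z_2$. At a place occurring in $Z_1$, the function $\Phi$ is
invariant under all integral extensions with an integral splitting along
$D$. By relative duality, $\widehat\Phi(\cB,s)$ vanishes unless
$s:\cA(-D)\to\cB\otimes K$ is integral there. If it is integral, then
$\widehat\Phi(\cB,s)$ depends on $Z_1$ only through $\chi$. We are led to
$$\mathcal Z_s(z)=\sum N(Z_1)^{-z},$$
where $Z_1$ is contained in the zero scheme of $s$ and avoids the places of
$Z_2$.

\begin{lem}\label{zeta}
Put $\delta_0=1/100k$, and suppose that $s$ has norms at most $e^\ka$ with
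respect to $\cN'$. Then $\mathcal Z_s$ is holomorphic for
$\Re z\ge1-\delta_0$, except for a pole of order $O(kd)$ at $1$. If
$N(Z_2)\le e^L$, then on the line $\Re z=1-\delta_0$,
$$\mathcal Z_s(z)\ll e^{O(d\ka)+\eps L}(1+|z|).$$
\end{lem}

\begin{proof}
Let $\sum m_iP_i$ be the part of the divisor of $s$ outside $D$, and let
$F_i$ be the residue field of $P_i$. Discard a set of places the product of
whose norms is $e^{O_*(L)}$. At the other places the zero scheme of $s$ is
the closure of its divisor, with disjoint \'etale components.

The punctual Hilbert scheme of length $l$ has $q^{l-1}+O(q^{l-2})$ points.
All of them lie on a smooth curve of multiplicity $m_i$ if $l\le m_i$. If
$l>m_i$, only $O(q^{l-2})$ do, since a curvilinear one must be tangent to the
curve. So the coefficient of $q_v^{-lz}$ is
$$q_v^{l-1}\sum_{m_i\ge l}\#\{\text{places of $F_i$ of degree one over }v\}
+O_*(q_v^{l-2}).$$
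There is no error for $l=1$. Therefore
$$\mathcal Z_s(z)=\mathcal G(z)\prod_i\prod_{l\le\min(k,m_i)}
\zeta_{F_i}(lz-l+1),$$
where the Euler product $\mathcal G$ converges absolutely for
$\Re z\ge1-\delta_0$.

A discarded or omitted place contributes $O(1)$ to $\mathcal G$, and the
product of these factors is $\ll e^{\eps L}$. The exception is a place where
$s$ vanishes on the whole fibre, which contributes $O(q_v)$. The product of
the latter norms is $e^{O(d\ka)}$.

The discriminants of the $F_i$ are $e^{O_*(L)}$. Theorem \ref{qrh}, with the
Borel--Carath\'eodory and three circles theorems, gives
$\zeta_{F_i}(z)\ll(|\operatorname{disc}F_i|(1+|z|))^\eps$ for
$\Re z\ge99/100$, away from the pole.
\end{proof}

\begin{proof}[Proof of \ref{ext} for $j=2$]
We have $\chi(\cB,\cA)=O(\eta L)$ and $\Delta(\cB)=L-\Delta(\cA)+O(\eta L)$.
By \eqref{one}, the term $s=0$ of \eqref{pois} gives the main term with an
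acceptable error. Terms in which $s$ has a norm greater than $e^\ka$ are
negligible, by rapid decay.

Take $k\ge4/c_1$ and $b=c_1/8$. Fix $Z_2$. Let $\mathcal S(t)$ be the sum of
$\widehat\Phi$ over $s\ne0$ and $Z_1$, with the variable $\chi$ translated so
that $\log N(Z_1)=t+O(1)$ on the support. Let $\nu(Z_2)$ be the number of
relevant $s$ which are integral for $Z_2$. By \ref{zeta},
$$\mathcal S(t)=e^tP(t)+O_*\bigl(\nu(Z_2)\,e^{(1-\delta_0)t+o(L)}\bigr)$$
for a polynomial $P$ of degree $O(kd)$. There are $\ll e^{2t}$ choices of
$Z_1$, so \ref{typeI} gives
$$\mathcal S(t)\ll e^{2t+(1/2-c_1)L}.$$
Comparing the two estimates bounds $P$ on $[bL,2bL]$. Since its degree is
bounded, the same bound holds on $[0,L]$ up to a constant. Hence, for all
$t\le L$,
$$\mathcal S(t)\ll e^t\bigl(e^{(1/2-c_1+2b)L}
+\nu(Z_2)e^{-\delta_0bL+o(L)}\bigr).$$

Take $t=\Delta(\cB)/2-\log N(Z_2)$ and integrate over $N(Z_2)\le e^L$. For the
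first term use \eqref{z2}. For the second, \ref{ideals} gives
$$\int\nu(Z_2)N(Z_2)^{-1}\,dZ_2\ll e^{(1/2+O(\eta))L}.$$
The result is $\ll e^{\Delta(\cB)/2+(1/2-c)L}$, which suffices for small
$\eta$.
\end{proof}

\section{The mass formula}

We complete the induction in three steps.

\begin{proof}[Proposition \ref{ext} implies \ref{sec} in the same rank]
Choose $\eta_2,\eta_1,\eta$ as in \ref{saving}, and small compared with the
constants of \ref{ext}. After lowering the height of $\cN$ by $O(\ka)$, rapid
decay allows us to assume that $s$ has norms at most $1$.

Sort the $s$ by their saturation $\cA$ and the map $\iota:A_0\to A$. The pair
$(A,\iota)$ is the same as an effective divisor $D'$. By \ref{saving} we may
restrict to $\eta_1$-small $\cA$, with $\Delta(\cA)\le\eta_2L$ if $j>2$. We may
also replace semistability of $\cE$ by that of $\cB$. Now apply
\eqref{unfold} and \ref{ext}. By \ref{upper}(ii), the pairs $(\cA,\iota)$ of a
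given type have measure at most $e^{\Delta(\cA)/2+\eta_1^2L}$. So the errors
add up to $O_*(e^{(1-c)L})$.

By \ref{adelic}, the main terms add up to $\sum_{D'}M(\Psi;A_0(D'))$, except
that some frames $\cA$ are missing. The main term for one $\cA$ is
$$\ll\omega(\iota)\,e^{\Delta(\cB)-\chi(\cB,\cA)}
\asymp\omega(\iota)\,e^{\Delta(\cE)+\chi(\cA,\cE)}.$$
Let $\cN_{D'}$ be the model of $A$ obtained by twisting $\cN$ by a horizontal
divisor. Then $\det\cA$ is its twist by a vertical divisor of some degree
$y$, and
$$\chi(\cA,\cE)\le\chi(\cN_{D'},\cE)-\tfrac12dy-\tfrac j2\Delta(\cA)+O(1)
\qquad(y\ge0).$$
By \ref{ideals}, the $\cA$ with given $y$ and $\Delta(\cA)$ have measure
$\ll e^{(1+\eps)(y+\Delta(\cA)/2)+\eps L}$. Negative $y$ are controlled by
$\omega$. Thus their contribution is
\begin{equation}\label{tail}
\ll\exp\bigl(\Delta(\cE)+\chi(\cN_{D'},\cE)-\tfrac13d|y|
-\tfrac14\Delta(\cA)+\eps L\bigr).
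\end{equation}
This estimate does not use $(*)$. If $\bc$ and $\bc'$ are the classes of
$\cE$ and $\cN_{D'}$ relative to $\cN$, then
\begin{equation}\label{twist}
\chi(\cN_{D'},\cE)-\chi(\cN,\cE)
=-\bc'\cdot\bc+\tfrac j2({\bc'}^2+\bk\cdot\bc')+O(1).
\end{equation}
This is at most $(-\beta(\cN_{D'})/2+O(\eta))L$. There are $e^{O(\eta_1^2)L}$
divisors $D'$. So the missing frames contribute $O_*(e^{(1-c)L})$.
\end{proof}

\begin{proof}[Statements \ref{mass} and \ref{sec} imply \ref{ext} in the next rank]
Use \eqref{pois} and \ref{stable}. The sheaf $\cB$ is $O(\eta)$-critical for
$\cN'$, and $\chi(\cB,\cA)=O(\eta L)$. The term $s=0$ gives the main term by
\ref{mass}. Here it is essential that the exponent in \ref{mass} does not
depend on $d$.

Condition $(*)$ passes to quotients, so \ref{sec} applies to the terms
$s\ne0$. We claim that each $M(\widehat\Phi;A_0(D'))$ is zero. Its domain of
integration is invariant under translation of $s_p$ by
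$\Hom(A(D'),B_p\otimes K)$. By Fourier inversion, the integral of
$\widehat\Phi$ over a coset of this space involves only extensions which split
after pushout to $A(D')$. Such an extension $E_p$ has a nonzero map to
$A(D')$. This contradicts $(*)$, so $\Phi$ vanishes on it.
\end{proof}

\begin{proof}[Proposition \ref{sec} implies \ref{mass} in the same rank]
By \ref{walls}(ii) it suffices to treat one large value of $d$. This value
does not depend on the bounded sets. A saving $e^{-cd\ka}$ is then a power
saving of the required kind.

Write $I$ and $I'$ for $e^{-L}$ times the integrals over $\fM^{ss}_\Lambda$
and $\fA_\Lambda$. Let $\Phi_0\ge|\Phi|$ be a test function of conductor $1$
which is independent of $\rho$. Choose $\cN$ so that the relative class of
$\cE$ has degree $d$, up to an error independent of $d$, so that its
$|\bz|$ is $O(1)$, and so that $a$ is a small positive multiple of $\eta$.
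Put $T=e^{\eta'd\ka}$, where $\eta'$ is very small, and suppose $|Y|\le T$.
For a place $p$ with $q_p\asymp T$, let $1_p$ be the characteristic function
of the condition
$$\mu^-(\cE\bmod p)\ge\deg\cN+d/2r+2g.$$

\emph{Step 1: summing over sections.}
Let $\varphi:V_0\to V_1$ be the complex computing $\RHom(\cN,E)$ which is dual
to
$$\Hom(\cO(-n)^N,\cN\otimes K)\to\Hom(R_E,\cN\otimes K).$$
Normalize the norms so that its singular values
$\sigma_{v,1}\le\sigma_{v,2}\le\cdots$ are at most $1$. Put
$$t=\prod_{v,i}\sigma_{v,i}^{-1},\qquad t^\flat=\prod_v\sigma_{v,1}^{-1}.$$
Thus $t$ measures the torsion in $H^1(\cE\otimes\cN^{-1})$. Let $\phi$ be the
standard Gaussian on $V_0(\A)$, and put
$\Xi=e^{-\chi(\cN,\cE)}\sum_{s\in\Hom(\cN,E)}\phi(s)$. On $\fA_\Lambda$,
define $\Xi$ by summing over all rational $s|_D$ and integrating over the
rest. With $\phi$ suitably normalized, Poisson summation gives in both cases
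\begin{equation}\label{xi}
\Xi=t\sum_e\widehat\phi(e),\qquad\widehat\phi(0)=1.
\end{equation}
The sum is over a lattice, and $\widehat\phi$ is a Gaussian.

Apply \ref{sec} to $1_p\Phi'\phi$, where $\Phi'\ll\Phi_0$ has conductor at
most $T^3$. For $D'$ of degree $k\ge1$ and height $h'$, the expression
\eqref{twist} is at most $-d(\ka k+h')/2+O(1)$. The number of divisors of
degree $k$ and height at most $h'$ is $\ll e^{(k+1)h'+\eps L}$. By
\eqref{tail}, the terms $D'\ne0$ are negligible. The same holds on
$\fA_\Lambda$ for the terms in which $s|_D$ vanishes somewhere, by Siegel's
mean value formula \cite{We}. The term $s=0$ is negligible by \ref{upper}(i),
since $a>0$. We obtain
\begin{equation}\label{step1}
I(1_p\Phi'\Xi)=I'(1_p\Phi'\Xi)+O_*(e^{-d\ka/4}),\qquad
I'(\Phi_0\Xi)\ll e^{\eps L}.
\end{equation}

Let $\Xi'$ correspond to the rescaling of $\cN$ which halves $a$. The lattice
in \eqref{xi} for $\Xi$ is that for $\Xi'$, dilated by at least $e^{cd\ka}$.
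Summing along each line gives $0\le\Xi-t\ll e^{-cd\ka}\Xi'$. Using
\eqref{step1} also for $\Xi'$, we find
\begin{equation}\label{step1b}
I(1_p\Phi't)=I'(1_p\Phi't)+O_*(e^{-cd\ka}).
\end{equation}

\emph{Step 2: removing $t$.}
Let $t_1$ be the analogue of $t$ for $\cN\otimes K$. We claim that
$t_1\gg t\,t^\flat$. Let $x,y$ be independent sections of $K$. For a subspace
$U\subset V_1^*$ of dimension $i\ge1$, the space $xU+yU$ has dimension at least
$i+1$. This holds uniformly on the compact Grassmannian, and over the residue
fields. So the $(i+1)$-st singular value for $\cN\otimes K$ is
$\ll\sigma_{v,i}$, and the first is $\ll\sigma_{v,1}$. The constants are $1$
outside $S$. This proves the claim.

At a finite place put $\tau_{v,l}=\prod_i\max(\sigma_{v,i},q_v^{-l})$. At an
infinite place use $q_v=2$ and a smoothed maximum. Put $f_{v,0}=1$ and
$f_{v,l}=\tau_{v,l}-\tau_{v,l-1}$. Then $f_{v,l}$ is bounded and has conductor
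$q_v^l$. It vanishes unless $q_v^l\ll\sigma_{v,1}^{-1}$. Put
$$W=\sum_{\prod q_v^{l_v}\le T}\ \prod_vf_{v,l_v}.$$
We have $tW=1$ unless $t^\flat\gg T$, and always $W\ll(t^\flat)^\eps$. Hence
$$|tW-1|\ll T^{-1/2}t_1.$$
Apply \eqref{step1b} to each of the $\ll T^{1+\eps}$ terms of $\Phi W$. Bound
the integrals of $t_1$ by \eqref{step1} for $\cN\otimes K$. This gives
$$I(1_p\Phi)=I'(1_p\Phi)+O_*(T^{-1/3}).$$

\emph{Step 3: removing $1_p$.}
We have $I'((1-1_p)\Phi_0)\ll1/T$. On $\fM^{ss}_\Lambda$ we may assume that
$\mu^+(E)-\mu^-(E)<d/4r$, by \ref{walls}(iii). Then $E$ itself satisfies the
open condition defining $1_p$. By \ref{slopes}(iii), the sheaf $\cE$ is given
by a point of $Q(F)$ of height $e^{O_*(L)}$. So the condition fails for only
$O_*(L)$ places $p$. Averaging over $p$ gives first $I(\Phi_0)\ll1$, and then
the theorem.
\end{proof}

\section{Rational points of bounded height}

We now fix a large $d$, and $o(1)$ refers to $L\to\infty$.

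A \emph{model} of $x\in X(F)$ is a torsion-free sheaf on the model of $C$
over $\cO_S$, with generic fibre $E_x$, taken up to twisting by fractional
ideals. We consider models with fibres in $\cC_m$.

The stable part of $Q$ with determinant $\Lambda_0$ is a Zariski locally
trivial $PGL_N$-torsor over $X$. Hence every smooth function on the compact
space $X(F_S)$ is the fibre integral of a smooth function with compact
support. Using such a function, and a cutoff in $h$, sums over models become
integrals over bounded subsets of $\fM_{\Lambda_0}$. By \ref{walls}, the
choices of $d$, of $n$ and of the frames at $S$ affect the semistability of
only $o(e^L)$ models with $\Delta=L+O(1)$.

For large $S$, each $x$ has a unique \emph{canonical} model, all of whose
fibres are stable. Since $-K_X=\det\RHom(E,E)^{-1}$, we may arrange that its
discriminant is $\log H(x)$. We assume that the metric is smooth. The general
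case follows from this one by equidistribution.

\begin{coro}\label{equi}
Give each semistable model the mass $e^{-L}$. As $L\to\infty$, the joint
distribution of its point in $X(F_S)$, its local models, $\Delta-L$ and its
$D$-structure converges to the Tamagawa measure. In the limit:

{\rm(i)} given the other data, the $D$-structure is distributed, up to
scalars, by the invariant probability measure on
$\prod_{P\in D}SL_r(\A_{F(P)})/SL_r(F(P))$;

{\rm(ii)} the part where all fibres are stable carries the measure
$\frac12\tau_H\otimes e^y\,dy$, where $y=\Delta-L$;

{\rm(iii)} the mass of $\{|y|\le1\}$ is bounded independently of $m$ and $D$.
\end{coro}

\begin{proof}
The convergence is \ref{mass}, and (i) follows from the definition of $\fA$.
For $D=\emptyset$, the quotient of the stable part of
$\widehat Q_{\Lambda_0}$ by $G$ is the $\mathbf G_m$-torsor attached to
$\Theta$ \cite{DN}. This is the universal torsor of $X$. Its gauge form gives
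$\tau_H$ times $|u|^2\,d^\times u$, where $H=|u|^2$ \cite{Sa}. This is (ii).
Assertion (iii) follows from the Siegel formula \cite{HN}.
\end{proof}

\begin{prop}\label{thin}
The set $X_{\rm exc}$ is thin. The number of $x\notin X_{\rm exc}$ with
$\log H(x)=L+O(1)$ whose canonical model is not semistable is
$\ll e^{(1-c)L}$.
\end{prop}

\begin{proof}
Only finitely many ranks and degrees of $E'$ occur in the definition of
$X_{\rm exc}$. For each, the stack of pairs $E'\subset E$ with
$\det E=\Lambda_0$ is irreducible. Its relative dimension over $X$ is
$\chi({E'}^*\otimes E/E')\le0$. It dominates a component of $\Pic C$, so it is
not birational to the Fano variety $X$. Thus $X_{\rm exc}$ is thin.

The spaces $H^0(E_x(n))$ form a vector bundle on the projective variety $X$.
So they have bases of height $e^{O_*(L)}$. As in \ref{slopes}(iii), the
Harder--Narasimhan factors $\cE_i$ of the canonical model have bounded
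degree.

For $i<k$, let $x_{ik}$ and $\bz_{ik}$ be the first and last components of
$\xi_{ik}$, and put $\tau_{ik}=\mu_\ka(\cE_i)-\mu_\ka(\cE_k)\ge-O(1)$. Put
$s_l=\sum_{i\le l<k}r_ir_kx_{ik}$, and let $E^l$ be the $l$-th term of the
filtration. Since $x\notin X_{\rm exc}$, the integer
$$s_l':=\chi((E^l)^*\otimes E/E^l)=s_l-\rk E^l\,(r-\rk E^l)(g-1)$$
is positive. Hence $s'_l\ge s_l/r^2g$. Put
$J=\sum_{i<k}r_ir_k(\ka x_{ik}^2+\frac12|\bz_{ik}|^2)$. By \eqref{disc} and
\ref{rr},
\begin{align*}
\Delta&=\sum_i\frac r{r_i}\Delta_i+2\sum_l\tau_{l,l+1}s_l+2J+O(1),\\
-\sum_{i<k}\chi(\cE_i,\cE_k)&=\sum_i\frac{r-r_i}{2r_i}\Delta_i
+\sum_l\tau_{l,l+1}s_l'+J+O\Bigl(\ka\sum|x_{ik}|\Bigr)+O(1).
\end{align*}
Each term of the first line is at least $-O(1)$, and hence is $O(L)$. So
$x_{ik}=O(d)$, and the second line is at least $L/2r^2g-O(L/d)$.

As in \ref{strata}, we have $\theta(\cE_i,\cE_k\otimes K)\ll e^{O(L/d)}$. By
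\eqref{hall} and \ref{upper}(i), each collection of types contributes at most
$\exp(\Delta+\sum_{i<k}\chi(\cE_i,\cE_k)+\eps L)$ when $d$ is large. The
number of collections is a power of $L$.
\end{proof}

It remains to remove the models which are not canonical. Fix $\delta>0$, and
call a place $v$ \emph{large} if $q_v>e^{\delta L}$.

\begin{prop}\label{sieve}
The number of semistable models with $|\Delta-L|\le1$ whose fibre at some
large place is not a stable bundle is $o(e^L)$.
\end{prop}

We will show that almost every model is one of many Hecke modifications of a
model of lower height, and that few modifications of a given model can have an
unstable fibre at a large place. The proof is divided into lemmas.

For a bundle $E$ of rank $r$ on a curve, put
$$k(E)=\max_{E'\subset E}\,(r\deg E'-\rk E'\deg E).$$
For a reduced divisor $P$ of degree $b$ and a rank one quotient $\lambda$ of
$E|_P$, let $E_\lambda$ be the kernel of $E\to\lambda$.

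\begin{lem}\label{generic}
Let $k_0$ be given and let $b$ be a large multiple of $r$. Suppose that
$\deg E$ is prime to $r$ and that $k(E)\le k_0$. Then the
$\lambda\in(\mathbf P^{r-1})^b$ for which $E_\lambda$ is unstable lie on a
hypersurface of degree bounded in terms of $b$ and $k_0$. For fixed $P$ the
same holds on almost all fibres of the model of $C$.
\end{lem}

\begin{proof}
By boundedness and spreading out, it suffices to show in characteristic zero
that the general $E_\lambda$ is stable. Let $A'\subset E_\lambda$ be the
maximal destabilizing subbundle, of rank $r_1=r-r_2$. Put
$k'=r\deg A'-r_1\deg E_\lambda>0$. Let $A$ be its saturation in $E$, and let
$b'$ be the length of $A/A'$. Then $\lambda$ kills $A$ at $b-b'$ points, which
imposes $r_1(b-b')$ conditions. The subbundle $A$ moves in a family of
dimension at most $h^0(A^*\otimes E/A)$. By Riemann--Roch, such $\lambda$ have
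codimension at least
$$k'+r_2b'+r_1r_2(g-1)-h^1(A^*\otimes E/A).$$
The last term is bounded in terms of $k_0$. So the codimension is positive
unless $k'$ and $b'$ are bounded independently of $b$. In that case
$\mu^+(A)\le\mu(E)-b/r+O(1)$, and $h^1=0$ for large $b$.
\end{proof}

Modifying a locally free model along its fibre $E_v$ lowers $\Delta$ by
$2k(E_v)\log q_v$. By \ref{bog}, a model with $\Delta\le L+1$ therefore has
$k(E_v)\le1/\delta$ at large places. Fix $b=rn_1(2g-2)$, large enough for
$k_0=1/\delta$ and for the inequality \eqref{div} below.

Fix a reduced divisor $P_0\in|K^{rn_1}|$. For a large number $R$, let
$\mathcal P$ be the set of irreducible $P\in|K^{rn_1}|$ which are close to
$P_0$ at the places of $S$ and have height $\log R+O(1)$. By Hilbert's
irreducibility theorem, $\#\mathcal P\gg R^{b-g+1}$. Put
$$t=\bigl(2(r-1)(g-1)+2\bigr)\log R.$$
We let $L\to\infty$ first and $R\to\infty$ afterwards. Constants below are
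independent of $R$ and $P$.

An \emph{edge} at $P$ is an exact sequence
$$0\to\cE\to\cE^+\to\cT\to0,\qquad\Delta(\cE)-\Delta(\cE^+)=t+O(1),$$
where $\cE$ and $\cE^+(-n_1)$ are locally free models, and $\cT$ is invertible
on the closure of $P$. We call $\cE$ a \emph{child} and $\cE^+$ a
\emph{parent}. At the places of $S$ we count edges with a fixed smooth weight,
compactly supported where both bundles are stable. By \ref{generic} and its
dual, the weight can be chosen with fibre integrals $\asymp1$ on both sides.

Let $N_P^+(\cE)$ and $N_P^-(\cE^+)$ be the numbers of parents and of children.
They count rational lines in the restriction to $P$, or in its dual. Let
$\mathbf E$ denote the mean over $D$-structures in \ref{equi}(i).

\begin{lem}\label{moments}
We have $\mathbf EN_P^+=R^{1+o(1)}e^{-t}$ and $\mathbf EN_P^-=R^{1+o(1)}$. On
either side, the mean density of pairs of distinct edges is at most $R^{o(1)}$
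times the product of the mean densities.
\end{lem}

\begin{proof}
Let $\cO$ be the order of $F(P)$ defined by the closure of $P$. Write $P$
also for its class. Then $\bk\cdot P=(2g-2)\log R+O(1)$. By \ref{rr}, up to
$O(1)$,
$$\log\operatorname{disc}\cO=P^2+\bk\cdot P,\qquad\chi(\cT,\cT)=-P^2,\qquad
\chi(\cT,\cE)=\chi(\cE,\cT)+r\,\bk\cdot P.$$
The condition on the discriminants is therefore equivalent to either of
$$-\chi(\cT,\cE)=-\tfrac12(t+P^2+r\bk\cdot P),\qquad
\chi(\cE^+,\cT)=\tfrac12(t-P^2-r\bk\cdot P).$$
By the class number formula and the Brauer--Siegel theorem, the metrized
invertible sheaves $\cT$ of a given degree have measure
$(\operatorname{disc}\cO)^{1/2}R^{o(1)}$.

For fixed $\cT$, edges are nowhere vanishing elements of $\Ext^1(\cT,\cE)$, or
of $\Hom(\cE^+,\cT)$. Their local densities have product $\asymp1$, as
$r\ge2$. By Siegel's formula \cite{We}, their mean numbers are
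$\asymp e^{-\chi(\cT,\cE)}$ and $\asymp e^{\chi(\cE^+,\cT)}$. Hence
$\mathbf EN_P^\pm=R^{o(1)}e^{\mp t/2-(r-1)\bk\cdot P/2}$, which is the first
assertion.

Distinct edges give vectors which are independent over $F(P)$. For $r\ge3$,
the group $SL_r$ is transitive on such pairs, and the same formula gives the
product of the densities. For $r=2$ apply it separately to each value of the
determinant of the pair. The local densities are at most $R^{o(1)}$ times the
uniform one. Integration over the second sheaf $\cT$ turns the sum over
determinants into a count of ideals of $\cO$ of norm at most some $V$. By
\ref{ideals}, there are at most $VR^{o(1)}$ of them. By Brauer--Siegel again,
this is the expected volume up to $R^{o(1)}$.
\end{proof}

Call a locally free model \emph{bad} if it has an unstable fibre at a large
place. Choose one such place for each bad model.

Fix $P$, and consider parents whose lattice $\cE^+|_P$ lies, up to scalars, in
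a given compact set. Choose a reduced basis of this lattice. In this basis the
children are given by elements $\lambda$ of a finite subset of
$\mathbf P^{r-1}(F(P))$, which is independent of $L$.

\begin{lem}\label{primes}
There is a constant $C_1$ with the following property. For all but $o(e^L)$ of
these semistable parents, the bad children account for at most $C_1$ distinct
places.
\end{lem}

\begin{proof}
Let $V$ be the variety of framed bundles $E^+$ of determinant $\Lambda_0(P)$
with a basis of $E^+|_P$. Here the frames are taken for a fixed $n$,
independent of $R$. Embed $V$ by the Pl\"ucker coordinates of the frame and by
its matrix at $P$. Let $V_\lambda\subset V$ be the closed subset where
$E^+_\lambda$ is unstable. The map $E^+\mapsto E^+_\lambda$ to the stack of
bundles is smooth, and unstable bundles have codimension at least two. So
$V_\lambda$ has codimension at least two. Geometrically, the pairs
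$(V,V_\lambda)$ lie in one family of finite type, so their degrees are
bounded.

Let $I$ be a set of $\lambda$'s. In degree $l$, the Hilbert function of $V$ is
$\gg l^{\dim V}$, and that of each $V_\lambda$ is $\ll l^{\dim V-2}$. So there
is a form $f$ of degree $\ll|I|^{1/2}$ which vanishes on all $V_\lambda$ with
$\lambda\in I$, but not on $V$.

The translates of $f$ under $G(F)\times F(P)^\times$ have the same properties.
Finitely many of them define their common zero set. Its stable part comes from
a proper closed subset of the bundle of projective bases over $X$. By
\ref{equi}, only $o(e^L)$ parents lie in this subset. We discard them, for each
of the finitely many sets $I$.

By \ref{slopes}(iii), a reduced frame represents a remaining parent by a point
$y\in V(F)$ which is integral at all large places. Its logarithmic height is
at most $C_2L+O_P(1)$, with $C_2$ independent of $P$. Suppose that the children
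$\lambda\in I$ are bad at distinct places. Some translate of $f$ is nonzero at
$y$, and it vanishes at $y$ modulo each of these places. The product formula
gives $|I|\,\delta L\ll|I|^{1/2}L+O_P(1)$. So $|I|$ is bounded.
\end{proof}

\begin{lem}\label{hyper}
Let $M_P(\cE^+)$ be the largest number of children on a hypersurface as in
\ref{generic}. Then $\mathbf EM_P\ll R^{1-c_2}$, for some $c_2>0$ depending on
$b$.
\end{lem}

\begin{proof}
Let $u$ be the real dimension of $\mathbf P^{r-1}(F(P)\otimes\R)$, and put
$\varrho=R^{-1/u}$. Let $J$ be the number of pairs of children, equal or not,
at distance $O(\varrho)$. By \ref{moments}, $\mathbf EJ\le R^{1+o(1)}$. A
hypersurface of bounded degree is covered by $O(\varrho^{1-u})$ balls of radius
$\varrho$. The Cauchy--Schwarz inequality gives $M_P^2\ll\varrho^{1-u}J$. Hence
$\mathbf EM_P^2\le R^{2-1/u+o(1)}$.
\end{proof}

\begin{proof}[Proof of \ref{sieve}]
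Suppose first that $\cE$ is not locally free at a large place $v$, and has
colength $l$ in its double dual there. The double dual at $v$ is semistable,
and its discriminant is smaller by $2rl\log q_v$. By \ref{upper}(i) and
\ref{ideals}(iii), the number of such $\cE$ is
$$\ll e^{(1+\delta/2)L}\sum_{v\ \rm large}\ \sum_{1\le l\le1/\delta}q_v^{-rl}
=o(e^L)$$
for large $d$. The same bound can be combined with \ref{mass} at the places
which are not large. It shows that, outside a set of arbitrarily small
density, our models are locally free away from a fixed finite set of places,
and have bounded colength at those places. Passing to the double dual, we are
reduced to bounding the number of bad models, with $\Delta=L+O(1)$.

Let $\pi$ be the upper limit of $e^{-L}$ times their number. Let $N_P^*$ be a
continuous truncation of $N_P^+$ to a large compact set of lattices. The
parents then have lattices in a compact set. They are almost semistable for
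large $d$, so by \ref{walls} we may assume that they are semistable.

The children which are bad at one large place lie on a hypersurface modulo
that place, by \ref{generic}. They belong to a fixed finite set, so for large
$L$ they lie on such a hypersurface in characteristic zero. By \ref{primes},
almost every parent has at most $C_1M_P$ bad children. The parents have
discriminant $L-t+O(1)$. So \ref{equi} and \ref{hyper} give
\begin{equation}\label{badsum}
\limsup_{L\to\infty}e^{-L}\sum_{\cE\ \rm bad}N_P^*(\cE)\ll R^{1-c_2}e^{-t}.
\end{equation}

Put $N^*=\sum_{P\in\mathcal P}N_P^*$. For large $b$ and large truncations,
\ref{moments} gives
\begin{equation}\label{div}
\mathbf EN^*=\#\mathcal P\cdot R^{1+o(1)}e^{-t}\ge R.
\end{equation}
Apply \ref{equi} with $D=\sum_{P\in\mathcal P}P$. Given the local data, the
$N_P^*$ are independent. By \ref{moments}, the variance of $N^*$ is at most
$R^{o(1)}\mathbf EN^*$. So the locally free models with
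$N^*\le\frac12\mathbf EN^*$ have limiting mass at most $R^{-1+o(1)}$. Summing
\eqref{badsum} over $P$ bounds the remaining bad models. We obtain
$$\pi\le R^{-1+o(1)}+R^{-c_2+o(1)}.$$
Letting $R\to\infty$ gives $\pi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $2\delta$ be the exponent of \ref{mass} for $j=r$ and $D=\emptyset$. The
condition that the fibre at $v$ is not a stable bundle has conductor $q_v$. It
defines a locus of codimension at least two. If $v$ is not large, it therefore
holds for
$$\ll q_v^{-2}e^L+e^{(1-2\delta)L}$$
semistable models with $\Delta=L+O(1)$. Sum this over the places outside a
finite set $S'$, and use \ref{sieve} for the large places. Among the models
which are stable at the places of $S'\setminus S$, those which are not
canonical have limiting mass $\ll\sum_{v\notin S'}q_v^{-2}$.

Let $S'$ grow. By \ref{equi}(ii), the pairs $(x,\log H(x)-L)$ with semistable
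canonical model, each taken with mass $e^{-L}$, equidistribute towards
$\frac12\tau_H\otimes e^y\,dy$.

A thin set lies in open and closed subsets of $X(\A)$ of arbitrarily small
Tamagawa measure \cite[Theorem 1.2 and its proof]{BL}. So we may remove the
points of $X_{\rm exc}$. By \ref{thin}, we may then drop the condition of
semistability. Summing over intervals of $\log H$ gives the theorem.
\end{proof}

\section{Appendix: zeta functions of ideals}

Fix an adelic model of a line bundle $\Lambda$. For $v\notin S$, a torsion-free
model of rank one with this determinant is its product with the ideal of a
finite subscheme $Z_v$. Let $N(Z_v)$ be the index of this ideal. For $v\in S$,
let $Z_v$ denote the frame $\gamma_v$, and let $N(Z_v)\gg1$ be the local factor
of $e^{\Delta/2}$. Put $N(Z)=\prod N(Z_v)$. The measure $dZ$ is the counting
measure outside $S$ and the Haar measure at $S$.

\begin{prop}\label{ideals}
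{\rm(i)} For each $v$ and $z>1$, the integral $\int N(Z_v)^{-z}dZ_v$ over a
bounded set converges, uniformly in $\Lambda$. For $v\notin S$ and fixed $l$,
there are $O(q_v^l)$ subschemes of colength $l$, and $O(q_v^{l-1})$ of them meet
$D$.

{\rm(ii)} Let $f$ be a nonzero section, with norms at most $1$, of a line
bundle of bounded degree and height $h$. The integral of $N(Z)^{-1-\eps}$ over
the $Z$ on which $f$ vanishes outside $S$ is $\ll e^{\eps h}$.

{\rm(iii)} For $v\notin S$ and fixed $l$, a locally free model of rank $r$ has
$O(q_v^{rl})$ subsheaves of colength $l$ over $v$.
\end{prop}

\begin{proof}
Consider a two-dimensional regular local ring with $q$ residue classes. By
\cite{Lu}, the generating function of its ideals by colength is
$\prod_{i\ge1}(1-q^{i-1}T^i)^{-1}$. Taking the product over the closed points of
a fibre gives (i) for $v\notin S$.

For $v\in S$, take $D=\emptyset$. On $\widehat Q_\Lambda$, the sheaves with
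torsion form the divisor of a function $y$. We have $N(Z_v)\asymp|y|_v^{-1}$, and
the Haar measure is $|y|_v^{-2}$ times the gauge measure. So we must show that
$|y|^{-\sigma}$ is locally integrable for $\sigma<1$. This is a numerical
condition on a log resolution of the divisor. It holds because the integral
converges at a good place over which all components of the resolution have
points. Twisting identifies the stacks for different $\Lambda$, so the
resolution can be chosen simultaneously. This gives uniformity.

For (ii), the factor of a closed point $x$ of the divisor of $f$ is
$\prod_i(1-N(x)^{-1-i\eps})^{-1}$. The product over the horizontal components is
$O(1)$. Each vertical component contributes $O(1)$, and the product of the
norms of their places is $\ll e^h$.

For (iii), let $\varpi$ be a uniformizer at $v$ and let $M$ be a subsheaf. Put
$M'=(M:\varpi)$. Let $\bar M\subset\bar M'$ be the images in the special fibre,
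with colengths $l_0\ge l_1$. Then $M$ has colength $l_0$ in $M'$. Given $M'$,
there are $O(q_v^{r(l_0-l_1)})$ choices of $\bar M$. The sheaf $M/\varpi M'$ is a
lifting of $\bar M$ to $M'/\varpi M'$, whose torsion has length $l_1$. There are
at most $q_v^{rl_1}$ liftings. Induction on $l$ completes the proof.
\end{proof}

\begin{thebibliography}{FMT}
\bibitem[BM]{BM} V. Batyrev, Yu. Manin, \emph{Sur le nombre des points
rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286
(1990).
\bibitem[BT]{BT} V. Batyrev, Yu. Tschinkel, \emph{Height zeta functions of
toric varieties}, J. Math. Sci. 82 (1996).
\bibitem[BL]{BL} T. Browning, D. Loughran, \emph{Sieving rational points on
varieties}, Trans. Amer. Math. Soc. 371 (2019).
\bibitem[CLT]{CLT} A. Chambert-Loir, Yu. Tschinkel, \emph{On the distribution
of points of bounded height on equivariant compactifications of vector
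groups}, Invent. Math. 148 (2002).
\bibitem[CW]{CW} I. Coskun, M. Woolf, \emph{The stable cohomology of moduli
spaces of sheaves on surfaces}, J. Differential Geom. 121 (2022).
\bibitem[CT]{CT} Cureton, Thorner, preprint (2026), Theorem 1.1 and
Corollary 1.2, as quoted in the introduction of \cite{Liu}.
\bibitem[De]{De} P. Deligne, \emph{Le d\'eterminant de la cohomologie},
Contemp. Math. 67 (1987).
\bibitem[DN]{DN} J.-M. Drezet, M. S. Narasimhan, \emph{Groupe de Picard des
vari\'et\'es de modules de fibr\'es semi-stables sur les courbes
alg\'ebriques}, Invent. Math. 97 (1989).
\bibitem[Ek]{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder
theorem}, Comment. Math. Univ. St. Paul. 40 (1991).
\bibitem[Fa]{Fa} G. Faltings, \emph{Stable $G$-bundles and projective
connections}, J. Algebraic Geom. 2 (1993).
\bibitem[FMT]{FMT} J. Franke, Yu. Manin, Yu. Tschinkel, \emph{Rational points
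of bounded height on Fano varieties}, Invent. Math. 95 (1989).
\bibitem[Gr]{Gr} \emph{Manin's conjecture for equivariant compactifications of
algebraic groups and homogeneous spaces}, arXiv:2612.37749.
\bibitem[HN]{HN} G. Harder, M. S. Narasimhan, \emph{On the cohomology groups of
moduli spaces of vector bundles on curves}, Math. Ann. 212 (1975).
\bibitem[La]{La} A. Langer, \emph{Semistable sheaves in positive
characteristic}, Ann. of Math. 159 (2004).
\bibitem[Lau]{Lau} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique
pour les corps de fonctions}, Duke Math. J. 54 (1987).
\bibitem[Liu]{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions
over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.
\bibitem[Lu]{Lu} G. Lustig, \emph{\"Uber die Zetafunktion einer arithmetischen
Mannigfaltigkeit}, Math. Nachr. 14 (1955).
\bibitem[Mo]{Mo} A. Moriwaki, \emph{Subsheaves of a hermitian torsion free
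coherent sheaf on an arithmetic variety}, arXiv:math/0612268.
\bibitem[MT]{MT} Y. Mustopa, M. Teixidor i Bigas, \emph{Rational curves on
moduli spaces of vector bundles}, arXiv:2007.10511.
\bibitem[NR]{NR} M. S. Narasimhan, S. Ramanan, \emph{Geometry of Hecke cycles
I}, in: C. P. Ramanujam, a tribute, Springer, 1978.
\bibitem[OG]{OG} K. O'Grady, \emph{Moduli of vector bundles on projective
surfaces: some basic results}, Invent. Math. 123 (1996).
\bibitem[OA]{OA} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free
half-plane $\Re s>7/8$}, preprint (2026).
\bibitem[Pe1]{Pe1} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les
vari\'et\'es de Fano}, Duke Math. J. 79 (1995).
\bibitem[Pe2]{Pe2} E. Peyre, \emph{Points de hauteur born\'ee, topologie
ad\'elique et mesures de Tamagawa}, J. Th\'eor. Nombres Bordeaux 15 (2003).
\bibitem[Ra]{Ra} S. Ramanan, \emph{The moduli spaces of vector bundles over an
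algebraic curve}, Math. Ann. 200 (1973).
\bibitem[Sa]{Sa} P. Salberger, \emph{Tamagawa measures on universal torsors and
points of bounded height on Fano varieties}, Ast\'erisque 251 (1998).
\bibitem[We]{We} A. Weil, \emph{Adeles and algebraic groups}, Progr. Math. 23,
Birkh\"auser, 1982.
\end{thebibliography}
\end{document}
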